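\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{CP}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\title{Lyapunov exponents and periodic points of polynomial-like maps}
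\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification: 32H50, 37F80, 32U25.}
\thanks{\textit{Keywords: polynomial-like maps, equilibrium measure, dynamical degrees, Lyapunov exponents, repelling periodic points.}}

\begin{document}

\begin{abstract}
A polynomial-like map is a proper holomorphic map onto a convex domain of $\C^k$ from a relatively compact open subset of that domain. Dinh and Sibony showed that its equilibrium measure has positive Lyapunov exponents, is exponentially mixing and describes the distribution of repelling cycles, provided that the map has large topological degree. We prove these three properties for every polynomial-like map of degree at least two. We also prove that the topological degree always exceeds the dynamical degree of order $k-1$, and that a map has large topological degree exactly when its Julia set lies in no analytic hypersurface.
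\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $V$ be a bounded convex open subset of $\C^k$ and let $U\Subset V$ be open. A proper holomorphic map $f:U\to V$ is called \textit{polynomial-like}. It is a branched covering, and we always assume that its topological degree $d$ is at least $2$. Lifts of endomorphisms of $\PP^{k-1}$ and their small transcendental perturbations restrict to such maps. The \textit{filled Julia set} is the compact set $K=\bigcap_{n\ge 0} f^{-n}(V)$. The backward dynamics acts on functions through the operator
\[
\Lambda\varphi(z)=\frac1d\sum_{f(x)=z}\varphi(x),
\]
where preimages are counted with multiplicity. Dinh and Sibony \cite{DS03} constructed a mixing probability measure $\mu$ of maximal entropy on $K$, the \textit{equilibrium measure}, as the limit of the normalized pull-backs of a smooth probability measure. Its support $J$ is the \textit{Julia set}.

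For $k=1$ these maps were introduced by Douady and Hubbard, and the following is classical (see \cite{DH85}, \cite{Lyu83}, \cite{DS10}).

\begin{theorem}\label{dim one}
If $k=1$, the Lyapunov exponent of $\mu$ is positive and the repelling periodic points are equidistributed with respect to $\mu$.
\end{theorem}

Positivity comes from a count of areas: the $d^n$ preimages of a typical small set have to fit in $U$. When $k\ge2$, the same count controls only the sum of the exponents. This leaves the following problem.

\begin{question}
Let $f$ be a polynomial-like map in dimension $k\ge2$. Are all the Lyapunov exponents of $\mu$ positive? Are repelling periodic points dense in $J$, and equidistributed with respect to $\mu$?
\end{question}

We show that the answer is yes. Put $\omega=dd^c|z|^2$ and denote by $\|T\|_W$ the mass of a current $T$ on an open set $W$ with $U\Subset W\Subset V$. The \textit{dynamical degree of order $k-1$} is
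\[
d_{k-1}=\limsup_{n\to\infty}\|(f^n)_*\omega\|_W^{1/n}.
\]
It does not depend on $W$, see \cite{DS10}.

\begin{thm}\label{main}
Let $f$ be a polynomial-like map of topological degree $d\ge2$ in $\C^k$.
\begin{enumerate}
\item We have $d_{k-1}<d$.
\item Every Lyapunov exponent of $\mu$ is at least $\frac12\log(d/d_{k-1})>0$.
\item If $R_n$ is the set of repelling fixed points of $f^n$ in $J$, then $d^{-n}\sum_{a\in R_n}\delta_a$ converges to $\mu$.
\item For each $\beta\in(0,1]$ there are $C>0$ and $\theta<1$ such that
\[
\bigl|\pair{\mu}{\varphi\cdot(\xi\circ f^n)}-\pair{\mu}{\varphi}\pair{\mu}{\xi}\bigr|\le C\theta^n\|\varphi\|_{C^\beta}\|\xi\|_{L^\infty(\mu)}
\]
for all $\varphi\in C^\beta(\C^k)$, $\xi\in L^\infty(\mu)$ and $n\ge0$.
\end{enumerate}
\end{thm}

Here is what was known. For endomorphisms of $\PP^k$, the analogues of (2) and (3) are due to Briend and Duval \cite{BD99}. Define $d^*_{k-1}$ like $d_{k-1}$, with the supremum of $\|(f^n)_*T\|_W$ over all positive closed $(1,1)$-currents $T$ of mass one on $W$ in place of $\|(f^n)_*\omega\|_W$. One says that $f$ has \textit{large topological degree} if $d^*_{k-1}<d$. Dinh and Sibony \cite{DS03}, \cite{DS10} proved (2), (3) and (4) under this hypothesis, which is also the setting of the stability theory of \cite{Bia19}. The hypothesis is an open condition, but it can fail (Remark \ref{example}). Bianchi, Dinh and Rakhimov \cite{BDR24} proved that the dynamical degrees of any polynomial-like map form a non-decreasing sequence ending with $d$. Assertion (1) says that the last step is strict. That inequality, called dominance of the topological degree, is a hypothesis in \cite{BBR24}. To our knowledge, the Question has remained open since \cite{DS03}.

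The proof also explains how the topological degree can fail to be large. Let $X$ be the smallest analytic subset of $V$ containing $J$. We call it the \textit{analytic closure} of $J$.

\begin{thm}\label{structure}
The set $X$ has pure dimension, $f^{-1}(X)\subset X$ and $K\subset X$. A plurisubharmonic function on $V$ is $\mu$-integrable unless it is identically $-\infty$ on a component of $X$. Consequently, $f$ has large topological degree if and only if $J$, or equivalently $K$, is contained in no analytic hypersurface of $V$.
\end{thm}

Our approach shares its starting point, backward iteration, with the method by which Le \cite{Le22} excluded neutral eigenvalues for post-critically algebraic endomorphisms (see \cite{Le26}, \cite{SZ26} for recent work on those maps). Le lifts the backward dynamics to a space where it is single-valued and normal, and linearizes its neutral part by Ces\`aro averages. He then shows that a non-trivial neutral part would be trapped in an algebraic set which cannot contain it. Along an invariant subvariety, he treats the tangential and the transversal directions separately.

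Here the post-critical set may be dense, and we work with a cone of plurisubharmonic functions, on which $\Lambda$ acts. Inside $X$, we show that a neutral part would trap $J$ in a smaller analytic set. The theorems of Skoda and Siu play a role similar to that of the Fatou--Riesz theorem used in \cite{Le22}. Playing volume estimates against Lelong numbers is an idea from the work of Favre--Jonsson \cite{FJ03} and Guedj \cite{Gue03} on Green currents.

Outside $X$, a Schwarz lemma shows that all backward orbits approach $X$ exponentially fast. The two cases together give the following estimate, from which Theorem \ref{main} is derived.

\begin{thm}\label{decay}
There are $C>0$ and $\theta<1$ such that, for every Lipschitz plurisubharmonic function $\varphi$ on $V$ and every $n\ge0$,
\[
\sup_V\Lambda^n\varphi\le\pair{\mu}{\varphi}+C\theta^n\bigl(\|\varphi\|_\infty+\Lip\varphi\bigr).
\]
\end{thm}

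\textbf{Structure of the article:} Section \ref{sect closure} collects the results that we quote and the basic properties of $X$. Section \ref{sect inside} treats the backward dynamics inside $X$. Section \ref{sect outside} treats the transversal direction and completes the proofs of Theorems \ref{structure} and \ref{decay}. Theorem \ref{main} is proved in Section \ref{sect periodic}.

\textbf{Notations:}
\begin{itemize}
\item We write psh for plurisubharmonic, and $\ell_\psi(x)$ for the Lelong number of a psh function $\psi$ at $x$.
\item $C_f$ is the critical set of $f$ and $\Jac f$ is its complex Jacobian.
\item $\Reg X$ and $\Sing X$ are the regular and singular parts of $X$, and $\vol$ is the Euclidean volume on $X$.
\item $B(x,r)$ is the open Euclidean ball.
\item $C>0$, $c>0$ and $\theta\in(0,1)$ are constants independent of $n$, which may change from line to line.
\end{itemize}

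\section{The Julia set and its analytic closure}\label{sect closure}

The operator $\Lambda$ sends functions on $U$ to functions on $V$. It preserves continuous, holomorphic, pluriharmonic and psh functions. We use the following facts, which hold for all polynomial-like maps.

\begin{theorem}[{\cite{DS03}, \cite[Chapter 2]{DS10}}]\label{DS}
\leavevmode
\begin{itemize}
\item[(a)] The measure $\mu$ is invariant and mixing, and $\pair{\mu}{\Lambda\varphi}=\pair{\mu}{\varphi}$ for bounded Borel functions $\varphi$.
\item[(b)] The function $\log|\Jac f|$ is $\mu$-integrable.
\item[(c)] If $\varphi$ is continuous and psh on $V$, then $\Lambda^n\varphi\to\pair{\mu}{\varphi}$ in $L^1_{\rm loc}(V)$.
\item[(d)] The map $f^n$ has $d^n$ fixed points, counted with multiplicity.
\item[(e)] The map $f$ has large topological degree if and only if every psh function $\varphi\not\equiv-\infty$ on $V$ is $\mu$-integrable.
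\end{itemize}
\end{theorem}

By (a), $\Lambda$ is the adjoint of $\xi\mapsto\xi\circ f$ on $L^2(\mu)$, and $f^{-1}(J)=J$. For an analytic set $A\subset U$ we have $\mathbf 1_{f(A)}\le d\,\Lambda\mathbf 1_A$, so $\mu(f(A))\le d\,\mu(A)$. By (b), both $C_f$ and $f(C_f)$ are therefore $\mu$-null.

Fix convex open sets $U\Subset W_0\Subset W\Subset W_1\Subset V$ and a bound $L>1$ for $\|Df\|$ on the compact set $f^{-1}(\overline{W_1})$. The chain rule gives
\begin{equation}\label{lipschitz}
\|D_xf^n\|\le L^n\qquad\text{for }x\in f^{-n}(\overline{W_1}).
\end{equation}

We also need some classical properties of psh functions $\psi\not\equiv-\infty$ on a connected complex manifold, see \cite{Dem}.
\begin{itemize}
\item A sequence which is uniformly bounded above either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$.
\item The number $\ell_\psi(x)$ is additive in $\psi$, invariant under biholomorphisms, and upper semicontinuous in $x$ and in $\psi\in L^1_{\rm loc}$.
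\item (Skoda \cite{Sko72}) If $\alpha>0$ and $\alpha\,\ell_\psi(x)<2$, then $e^{-\alpha\psi}$ is integrable near $x$.
\item (Siu \cite{Siu74}) For $c>0$, the set $\{\ell_\psi\ge c\}$ is a proper analytic subset.
\end{itemize}

\begin{lemma}\label{harnack}
Let $O$ be a connected complex manifold, $Q\subset O$ a non-empty compact set, and $\nu$ a probability measure on $O$ with compact support and bounded density. There is $\kappa>0$ such that $\max_Q\psi\le\kappa\pair{\nu}{\psi}$ for every psh function $\psi\le0$ on $O$.
\end{lemma}

\begin{proof}
The psh functions $\psi\le0$ with $\max_Q\psi\ge-1$ form a relatively compact family in $L^1_{\rm loc}$, so $\pair{\nu}{\psi}$ is bounded on this family. The lemma follows by homogeneity.
\end{proof}

Since $V$ is Stein, $X$ is the common zero set of the holomorphic functions on $V$ which vanish on $J$.

\begin{proposition}\label{closure}
\leavevmode
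\begin{enumerate}
\item The set $X$ has finitely many irreducible components $X_1,\dots,X_s$. Each has positive $\mu$-measure, and none is contained in $f(C_f)$.
\item We have $f^{-1}(X)\subset X$.
\item The set $X$ has pure dimension $p\ge1$.
\item The set $X^0=X\setminus\bigl(\Sing X\cup f(U\cap\Sing X)\cup f(C_f)\bigr)$ has full $\mu$-measure, and $X\setminus X^0$ is analytic of dimension less than $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $X_i$ be a component and let $Y$ be an analytic subset of $V$ which does not contain $X_i$. Then $\mu(X_i\setminus Y)>0$. Otherwise $J$ would lie in the union of $X_i\cap Y$ and the other components, against the minimality of $X$. In particular every component meets the compact set $J$, so there are finitely many. None lies in the null set $f(C_f)$.

(2) Let $u$ be holomorphic on $V$ and zero on $J$. Since $f^{-1}(J)=J$, the holomorphic functions $\Lambda(u^m)$, $m\ge1$, vanish on $J$, hence on $X$. So for $y\in X$ all power sums of the values of $u$ on $f^{-1}(y)$ are zero, and these values are zero.

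(3) Let $X'$ be the union of the components of maximal dimension $p$. As $f$ is finite and open, $f^{-1}(X')$ has pure dimension $p$. By (2), it lies in $X'$. Ergodicity gives $\mu(X')=1$, so $X'=X$. If $p=0$, then (1) gives $\#f^{-1}(X)=d\,\#X$, which contradicts (2).

(4) Let $x\in J\cap\Reg X$ be non-critical. Near $x$, the set $f^{-1}(X)$ is a $p$-dimensional analytic subset of the $p$-dimensional manifold $X$, so it equals $X$. Hence $f(x)\in\Reg X$. Thus $J\cap\Reg X$ is forward invariant up to a null set. It has positive measure by the proof of (1), so it has full measure. Therefore $\Sing X$ and $f(U\cap\Sing X)$ are null. The last assertion follows from (1), (3) and the proper mapping theorem.
\end{proof}

\section{Backward dynamics inside the analytic closure}\label{sect inside}

This section contains the main step.

\begin{proposition}\label{inside}
There are $C>0$ and $\theta<1$ such that, for every bounded continuous psh function $\varphi$ on $V$ and every $n\ge0$,
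\[
\sup_X\Lambda^n\varphi\le\pair{\mu}{\varphi}+C\theta^n\|\varphi\|_\infty .
\]
Moreover, a psh function on $V$ which is not identically $-\infty$ on any $X_i$ is $\mu$-integrable.
\end{proposition}

\subsection{Strategy of the proof}
\begin{itemize}
\item[Step 1.] We lift $\Lambda$ to psh functions on a resolution of $X$.
\item[Step 2.] By normality, either $\Lambda$ contracts these functions exponentially modulo locally constant functions, or there is a function $\psi$ whose iterates drift linearly to $-\infty$. We call such a function neutral.
\item[Step 3.] A neutral function has positive Lelong numbers on a set of positive $\mu$-measure.
\item[Step 4.] A limit of its Ces\`aro averages has Lelong numbers bounded below $\mu$-almost everywhere. This contradicts the minimality of $X$.
\end{itemize}

\subsection{Lifting the backward dynamics to a resolution}
Let $\pi:\tX\to X$ be a resolution of singularities. It is proper, and we use it to identify $\Reg X$ with a dense open subset of $\tX$. The connected components $\tX_i$ of $\tX$ correspond to the $X_i$. Put $Q=\pi^{-1}(\overline U)$ and $Q_i=Q\cap\tX_i$. Choose connected open sets $O_i$ with $Q_i\subset O_i\Subset\tX_i$, and put $O=\bigcup O_i$. Let $\cP$ be the cone of psh functions on $O$ which are bounded above and are not identically $-\infty$ on any $O_i$.

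Near a point of $X^0$, each of the $d$ inverse branches of $f$ maps $X$ biholomorphically onto an open subset of $U\cap\Reg X$. So for $\psi\in\cP$, the function $\Lambda\psi$ is defined, psh and bounded above on $X^0$. It extends uniquely to a psh function on the whole of $\tX$. In particular $\Lambda$ acts on $\cP$, compatibly with its action on psh functions on $V$. The same description gives
\begin{equation}\label{lelong}
\ell_{\Lambda\psi}=\Lambda\ell_\psi\quad\text{on }X^0,\text{ hence $\mu$-almost everywhere.}
\end{equation}

Put $m_i=\mu(X_i)>0$, so that $\sum m_i=1$. The function $\Lambda\mathbf 1_{X_j}$ is locally constant on $X^0$. It therefore equals a constant $p_{ij}$ on the connected set $X^0\cap X_i$. The matrix $P=(p_{ij})$ is stochastic, and $\sum_i m_ip_{ij}=m_j$ by Theorem \ref{DS}(a). By mixing,
\begin{equation}\label{matrix}
(P^n)_{ij}=\frac{\mu\bigl(X_j\cap f^{-n}(X_i)\bigr)}{m_i}\longrightarrow m_j .
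\end{equation}
This convergence is exponential, as it always is when the powers of a matrix converge.

Choose smooth probability measures $\nu^i$ on $X_i$ with compact support in $U\cap X^0\cap X_i$, and put $\nu=\sum m_i\nu^i$. Define probability measures $\nu_n$ on $X\cap U$ by $\pair{\nu_n}{\psi}=\pair{\nu}{\Lambda^n\psi}$. Outside nowhere dense analytic sets, $f^n:f^{-n}(X)\to X$ is an unbranched covering with $d^n$ sheets, and $\nu_n=d^{-n}(f^n)^*\nu$. Hence $\nu_n\le CL^{2pn}\vol$ by \eqref{lipschitz}. If $\sigma$ is a smooth volume form on $\tX$, we obtain a constant $A>0$ such that
\begin{equation}\label{density}
\nu_n\le e^{An}\,\sigma|_Q\qquad(n\ge1).
\end{equation}

\subsection{Consequences of normality}
For $\psi\in\cP$, set
\[
S(\psi)=\sum_i m_i\sup_{O_i}\psi,\qquad M(\psi)=\sum_i m_i\max_{Q_i}\psi,\qquad \osc(\psi)=S(\psi)-\pair{\nu}{\psi}.
\]
The functional $\osc$ is non-negative, positively homogeneous and subadditive. It vanishes exactly on locally constant functions, and adding such a function does not change it. Lemma \ref{harnack}, applied to $\psi-\sup_{O_i}\psi$ on each $O_i$, gives $\kappa>0$ with
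\begin{equation}\label{gain}
M(\psi)\le S(\psi)-\kappa\osc(\psi).
\end{equation}
On $\tX_i$ we have $\Lambda\psi\le\sum_jp_{ij}\max_{Q_j}\psi$. Thus $S(\Lambda\psi)\le M(\psi)$, and by induction
\begin{equation}\label{drift}
\pair{\nu_n}{\psi}\le S(\Lambda^n\psi)\le S(\psi)-\kappa\sum_{j=0}^{n-1}\osc(\Lambda^j\psi).
\end{equation}

Our normal family is
\[
\cC=\{\psi\in\cP:\ \osc(\psi)\le1\text{ and }\pair{\nu^i}{\psi}=0\text{ for all }i\}.
\]
Its elements are at most $1/m_i$ on $O_i$, so $\cC$ is compact in $L^1_{\rm loc}(O)$. By \eqref{density} with $n=1$, the numbers $\pair{\nu^i}{\Lambda\psi}$ are bounded on $\cC$. Hence $\osc(\Lambda\psi)$ is bounded on $\cC$ too. Write $a(\psi)$ for the vector $(\pair{\nu^i}{\psi})_i$. Subtracting a locally constant function and rescaling, we get
\begin{equation}\label{one step}
\osc(\Lambda\psi)\le C\osc(\psi),\qquad |a(\Lambda\psi)-Pa(\psi)|\le C\osc(\psi)\qquad(\psi\in\cP).
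\end{equation}

\begin{lemma}\label{equidistribution}
As measures on $\overline U$, the $\nu_n$ converge weakly to $\mu$.
\end{lemma}

\begin{proof}
Let $\varphi$ be continuous and psh on $V$. Theorem \ref{DS}(a), (c) and Hartogs' lemma give
\[
\pair{\mu}{\varphi}=\pair{\mu}{\Lambda^n\varphi}\le M(\Lambda^n\varphi)\le S(\Lambda^n\varphi)\le\pair{\mu}{\varphi}+o(1).
\]
By \eqref{gain}, $\osc(\Lambda^n\varphi)\to0$. So $\pair{\nu_n}{\varphi}=S(\Lambda^n\varphi)-\osc(\Lambda^n\varphi)$ tends to $\pair{\mu}{\varphi}$. Differences of such functions are dense in $C^0(\overline U)$.
\end{proof}

Call $\psi\in\cP$ \textit{neutral} if $\limsup\frac1n\pair{\nu_n}{\psi}<0$. The model is a solution of $\Lambda\psi=\psi-c$ with $c>0$, for which $dd^c\psi$ is an eigenvector of eigenvalue $1$.

\begin{lemma}\label{dichotomy}
If no function is neutral, there are $C>0$ and $\theta<1$ such that $\osc(\Lambda^n\psi)\le C\theta^n\osc(\psi)$ for all $\psi\in\cP$ and $n\ge0$.
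\end{lemma}

\begin{proof}
We claim that there is $N$ such that every $\psi\in\cP$ satisfies $\osc(\Lambda^j\psi)\le\frac12\osc(\psi)$ for some $j$ with $1\le j\le N$. Together with \eqref{one step}, this gives the lemma.

If the claim fails, then for each $N$ there is $\psi_N\in\cC$ with $S(\psi_N)=\osc(\psi_N)=1$ and $\osc(\Lambda^j\psi_N)>\frac12$ for $j\le N$. By \eqref{drift}, $\pair{\nu_n}{\psi_N}\le1-\kappa n/2$ for $n\le N$. Let $\psi\in\cC$ be a limit point of $(\psi_N)$. For fixed $n$, the inequality passes to the limit by \eqref{density}. So $\psi$ is neutral.
\end{proof}

\subsection{Lelong numbers of a neutral function}

\begin{lemma}\label{skoda}
Let $\psi\in\cP$. There is a constant $C_\psi$ with $\pair{\nu_n}{\psi}\ge-C_\psi n$ for all $n\ge1$. If $\psi$ is neutral, then $\pair{\mu}{\ell_\psi}>0$.
\end{lemma}

\begin{proof}
We may assume $\psi\le0$. Let $Y\subset Q$ be a Borel set and let $\alpha>0$ be such that $I=\int_Ye^{-\alpha\psi}d\sigma$ is finite. If $t=\nu_n(Y)>0$, Jensen's inequality and \eqref{density} give
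\[
\frac1t\int_Y-\alpha\psi\,d\nu_n\le\log\Bigl(\frac1t\int_Ye^{-\alpha\psi}d\nu_n\Bigr)\le An+\log\frac It .
\]
Since $t\log(I/t)\le I$, we obtain
\begin{equation}\label{jensen}
\int_Y-\psi\,d\nu_n\le\frac{An\,\nu_n(Y)+I}{\alpha}.
\end{equation}
The function $\ell_\psi$ is bounded on the compact set $Q$. By Skoda's theorem we may take $Y=Q$ for some $\alpha=\alpha_0>0$. This proves the first assertion.

Suppose now that $\ell_\psi=0$ $\mu$-almost everywhere, and let $\eps>0$. The compact set $E=\pi(Q\cap\{\ell_\psi\ge\eps\})$ is $\mu$-null, because $\mu(\Sing X)=0$. Choose an open neighborhood $G$ of $E$ in $\C^k$ with $\mu(\overline G)<\eps$. By Lemma \ref{equidistribution}, $\nu_n(G)<\eps$ for large $n$. Apply \eqref{jensen} to $Q\cap\pi^{-1}(G)$ with $\alpha=\alpha_0$. On the compact set $Q\setminus\pi^{-1}(G)$ we have $\ell_\psi<\eps$, so we can apply \eqref{jensen} to that set with $\alpha=1/\eps$. Adding the two inequalities,
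\[
\limsup_{n\to\infty}\frac1n\pair{\nu_n}{-\psi}\le\frac{A\eps}{\alpha_0}+A\eps .
\]
As $\eps$ is arbitrary, $\psi$ is not neutral.
\end{proof}

\subsection{Ces\`aro averages of a neutral function}

\begin{proposition}\label{no neutral}
No function in $\cP$ is neutral.
\end{proposition}

\begin{proof}
Suppose that $\psi$ is neutral, and put $\gamma=\pair{\mu}{\ell_\psi}>0$. Consider
\[
\Psi_N=\frac1N\sum_{j=0}^{N-1}\Lambda^j\psi .
\]
By \eqref{drift} and the first part of Lemma \ref{skoda},
\[
\osc(\Psi_N)\le\frac1N\sum_{j=0}^{N-1}\osc(\Lambda^j\psi)\le\frac{S(\psi)+C_\psi N}{\kappa N}.
\]
So, after subtracting locally constant functions, the $\Psi_N$ lie in a fixed multiple of $\cC$.

By \eqref{lelong}, we have $\ell_{\Psi_N}=\frac1N\sum_{j<N}\Lambda^j\ell_\psi$ $\mu$-almost everywhere. By the mean ergodic theorem, this converges to $\gamma$ in $L^2(\mu)$. Pass to a subsequence along which $\ell_{\Psi_N}\to\gamma$ $\mu$-almost everywhere and the normalized $\Psi_N$ converge to some $\Psi\in\cP$. Upper semicontinuity gives $\ell_\Psi\ge\gamma$ $\mu$-almost everywhere. By \eqref{lelong} the same holds for $\Lambda\Psi$, which is psh on the whole of $\tX$.

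By Siu's theorem and the proper mapping theorem, $\pi(\{\ell_{\Lambda\Psi}\ge\gamma\})$ is an analytic subset of $V$ of dimension less than $p$. It has full $\mu$-measure, so it contains $J$. This contradicts the definition of $X$.
\end{proof}

\subsection{End of the proof}
Let $\psi\in\cP$ and put $a_n=a(\Lambda^n\psi)$. Lemma \ref{dichotomy}, Proposition \ref{no neutral} and \eqref{one step} give $a_{n+1}=Pa_n+e_n$ with $|e_n|\le C\theta^n\osc(\psi)$. Thus
\[
a_n=P^na_0+\sum_{j<n}P^{n-1-j}e_j .
\]
By \eqref{matrix}, all coordinates of $a_n$ converge exponentially fast to the same real number $b(\psi)=\lim\pair{\nu_n}{\psi}$. Since $\sup_{O_i}\Lambda^n\psi\le(a_n)_i+\osc(\Lambda^n\psi)/m_i$, we get
\begin{equation}\label{on O}
\sup_O\Lambda^n\psi\le b(\psi)+C\theta^n\bigl(\osc(\psi)+|a(\psi)|\bigr),
\end{equation}
with $C$ and $\theta$ independent of $\psi$.

Let $\varphi$ be psh on $V$ and not identically $-\infty$ on any $X_i$. It defines an element of $\cP$. By upper semicontinuity and Lemma \ref{equidistribution}, $\pair{\mu}{\varphi}\ge b(\varphi)>-\infty$. If $\varphi$ is bounded and continuous, then $b(\varphi)=\pair{\mu}{\varphi}$. Moreover $\sup_X\Lambda^{n+1}\varphi\le\sup_O\Lambda^n\varphi$, because $f^{-1}(X)\subset X\cap U$. So \eqref{on O} proves Proposition \ref{inside}. \qed

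\section{Backward dynamics outside the analytic closure: the transversal direction}\label{sect outside}

If $X=V$, Theorems \ref{structure} and \ref{decay} follow from Proposition \ref{inside} and Theorem \ref{DS}(e). In this section we assume that $X$ has codimension $q=k-p\ge1$. By Cartan's Theorem A, there is a holomorphic map $h=(h_1,\dots,h_m)$ on $V$ whose components vanish on $X$ and generate its ideal sheaf near $\overline W$.

\subsection{Contraction towards the analytic closure}

\begin{lemma}\label{ideal}
There is $C_0\ge1$ such that $|h|\le C_0^n\,|h\circ f^n|$ on $f^{-n}(\overline W)$ for all $n\ge1$.
\end{lemma}

\begin{proof}
A finite holomorphic map between manifolds of the same dimension is flat, so $f_*\mathcal O_U$ is locally free of rank $d$. Let $B$ be a small ball centered at a point of $\overline W$, and let $e_1,\dots,e_d\in\mathcal O(f^{-1}(B))$ be a basis over $B$. Write $h_j=\sum_i(c_{ij}\circ f)\,e_i$ on $f^{-1}(B)$, with $c_{ij}$ holomorphic on $B$.

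Let $y\in X^0\cap B$. As $y$ is not a critical value, the matrix $(e_i(x))_{i,\,x\in f^{-1}(y)}$ is invertible. As $h_j$ vanishes on $f^{-1}(y)\subset X$, we get $c_{ij}(y)=0$. By density, $c_{ij}$ vanishes on $X\cap B$. Hence $|c_{ij}|\le C|h|$ near the center of $B$. By compactness the lemma holds for $n=1$. The general case follows by iteration, since $U\subset W$.
\end{proof}

\begin{proposition}\label{contraction}
There are $C,c>0$ such that $\dist(x,X)\le Ce^{-cn}$ for all $n\ge1$ and all $x\in f^{-n}(V)$. In particular, $K\subset X$.
\end{proposition}

\begin{proof}
The functions
\[
u_n(z)=\max_{f^n(x)=z}\log|h(x)|
\]
are psh on $V$. Put $t_n=\sup_Wu_n$. Fix $z_0\in J$ and a ball $B(z_0,r)\Subset W$. Lemma \ref{ideal} gives $u_n(z)\le\log|z-z_0|+O(1)$ near $z_0$, with a constant depending on $n$. The Schwarz lemma for psh functions removes this dependence:
\[
u_n(z)-t_n\le\log\frac{|z-z_0|}{r}\qquad\text{on }B(z_0,r).
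\]
Apply Lemma \ref{harnack} on $W$, with the normalized Lebesgue measure of this ball. We find $c>0$, independent of $n$, such that $u_n\le t_n-c$ on $\overline U$. Since $u_{n+1}(z)=\max_{f(x)=z}u_n(x)$, this gives $t_{n+1}\le t_n-c$. Hence $|h|\le Ce^{-cn}$ on $f^{-n}(W)$, which contains $f^{-n-1}(V)$. We conclude with \L ojasiewicz's inequality: $\dist(\cdot,X)^N\le C|h|$ on $\overline U$ for some $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
The first two sentences are contained in Propositions \ref{closure}, \ref{inside} and \ref{contraction}. Since $J\subset K\subset X$, the sets $J$ and $K$ lie in the same analytic subsets of $V$. We have seen that $f$ has large topological degree if $X=V$. If $X\ne V$, then $J$ lies in a hypersurface and $\log|h|$ is not $\mu$-integrable. By Theorem \ref{DS}(e), the topological degree is then not large.
\end{proof}

\subsection{Inverse branches near the analytic closure}
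We use the inverse function theorem in the following quantitative form. Let $F$ be holomorphic on $B(x,R)$, with $\|D^2F\|\le A_0$ and $\|(D_xF)^{-1}\|\le b$. If $0<\tau\le\frac12$ and $\tau/(A_0b)\le R$, then
\begin{equation}\label{IFT}
F\text{ has a $\tfrac{b}{1-\tau}$-Lipschitz inverse branch on }B\Bigl(F(x),\frac{\tau}{2A_0b^2}\Bigr)
\end{equation}
which sends $F(x)$ to $x$.

\begin{lemma}\label{branches}
There are $\lambda>0$ and sets $Z_n\subset X\cap W$ with $\vol(Z_n)\le Ce^{-n}$ such that, for $n\ge1$ and $y\in(X\cap W)\setminus Z_n$, the map $f^n$ has $d^n$ distinct inverse branches on $B(y,e^{-\lambda n})$, all of them $e^{\lambda n}$-Lipschitz.
\end{lemma}

\begin{proof}
Discarding a set of volume zero, we consider only points $y\in W\cap\Reg X$ all of whose preimages $x\in f^{-n}(y)$ lie in $\Reg X$. Near such a point $x$ we have $f^{-n}(X)=X$, so $D_xf^n$ maps $T_xX$ into $T_yX$. Hence
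\[
|\Jac f^n(x)|=J^{\rm tan}_n(x)\,J^{\rm nor}_n(x),
\]
where the factors are the moduli of the determinants of the maps $T_xX\to T_yX$ and $\C^k/T_xX\to\C^k/T_yX$, for the Euclidean norms. By the area formula, the points $x$ with $J^{\rm tan}_n(x)<e^{-n}$ have an image of volume at most $e^{-2n}\vol(X\cap U)$.

For $x\in W\cap\Reg X$, the kernel of $D_xh$ is $T_xX$. Let $\rho(x)$ be the smallest of the $q$ non-zero singular values of $D_xh$. Since $h(x)=h(y)=0$, Lemma \ref{ideal} gives
\[
|D_xh(v)|\le C_0^n\,|D_yh(D_xf^n(v))|\le C\,C_0^n\dist\bigl(D_xf^n(v),T_yX\bigr)\qquad(v\in\C^k).
\]
Therefore $J^{\rm nor}_n(x)\ge\bigl(c\,C_0^{-n}\rho(x)\bigr)^q$. Every $q\times q$ minor of $D_xh$ has modulus at most $C\rho(x)$. On each $X_i$ one of these minors is not identically zero, and a small negative power of its modulus is locally integrable on $\tX_i$. So there is $\alpha>0$ with
\[
\vol\bigl(\{x\in U\cap\Reg X:\rho(x)<t\}\bigr)\le Ct^\alpha .
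\]
By \eqref{lipschitz}, the points $x$ with $\rho(x)<e^{-\lambda_1n}$ have an image of volume at most $CL^{2pn}e^{-\alpha\lambda_1n}$. This is at most $Ce^{-n}$ if $\lambda_1$ is large.

Let $Z_n$ be the union of the discarded set and these two images. If $y\notin Z_n$, all its preimages satisfy $|\Jac f^n(x)|\ge e^{-\lambda_2n}$, hence $\|(D_xf^n)^{-1}\|\le e^{\lambda_3n}$, for some constants $\lambda_2,\lambda_3$. In particular there are $d^n$ of them. By \eqref{lipschitz}, $f^n$ is defined on $B(x,cL^{-n})$ and maps this ball into $W_1$. Cauchy's estimate gives $\|D^2f^n\|\le CL^{2n}$ on the ball of half the radius. Now \eqref{IFT} applies.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{decay}]
Assume $\|\varphi\|_\infty+\Lip\varphi\le1$ and let $n$ be large. For $v\in\C^k$ with $|v|\le e^{-(\lambda+1)n}$, consider the continuous psh function
\[
w(y)=\max\bigl\{\Lambda^n\varphi(y+v)-\pair{\mu}{\varphi},\,0\bigr\}\qquad(y\in W).
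\]
It is bounded by $2$. Distinct inverse branches on a ball take distinct values at every point, so the branches of Lemma \ref{branches} give all preimages. Thus, for $y\in(X\cap W)\setminus Z_n$, we have $|\Lambda^n\varphi(y+v)-\Lambda^n\varphi(y)|\le e^{-n}$. Proposition \ref{inside} and the bound on $\vol(Z_n)$ now give
\[
\int_{X\cap W}w\,d\!\vol\le C\theta^n .
\]
A non-negative psh function satisfies the submean inequality on analytic sets: for $y\in X$, we have $w(y)\le Cr^{-2p}\int_{X\cap B(y,r)}w\,d\!\vol$. This follows from the Lelong--Jensen formula \cite[Chapter III]{Dem}. Hence $w\le C\theta^n$ on $X\cap W_0$.

As $v$ is arbitrary, $\Lambda^n\varphi\le\pair{\mu}{\varphi}+C\theta^n$ at all points of $U$ within distance $e^{-(\lambda+1)n}$ of $X$. By Proposition \ref{contraction}, there is an integer $N$, independent of $n$, such that these points include $f^{-Nn}(V)$. Therefore
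\[
\sup_V\Lambda^{(N+1)n}\varphi\le\pair{\mu}{\varphi}+C\theta^n .
\]
The sequence $\sup_V\Lambda^n\varphi$ is non-increasing, so the theorem follows.
\end{proof}

\section{Lyapunov exponents and periodic cycles}\label{sect periodic}

We now deduce Theorem \ref{main}. Throughout the section, $\varphi_0(z)=|z|^2$, so that $dd^c\Lambda^n\varphi_0=d^{-n}(f^n)_*\omega$.

\subsection{The dynamical degree and the speed of mixing}

\begin{proof}[Proof of Theorem \ref{main} -- assertions (1) and (4)]
Let $\varphi$ be Lipschitz and psh on $V$, and put $s_n=\sup_V\Lambda^n\varphi-\pair{\mu}{\varphi}$. By Theorem \ref{decay}, $0\le s_n\le C\theta^n(\|\varphi\|_\infty+\Lip\varphi)$. The psh function $u=\Lambda^n\varphi-\pair{\mu}{\varphi}-s_n$ is non-positive and $\pair{\mu}{u}=-s_n$. So $\max_Ju\ge-s_n$, and Lemma \ref{harnack} gives $\|u\|_{L^1(W_1)}\le Cs_n$. Integrating by parts against a cut-off function, we get $\|dd^c\Lambda^n\varphi\|_W\le Cs_n$. For $\varphi=\varphi_0$ this yields $d_{k-1}\le\theta d<d$.

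We also have $\|\Lambda^n\varphi-\pair{\mu}{\varphi}\|_{L^1(\mu)}\le2s_n$. A real $C^2$ function $\varphi$ becomes psh after adding $C\|\varphi\|_{C^2}\,\varphi_0$. Hence
\[
\|\Lambda^n\varphi-\pair{\mu}{\varphi}\|_{L^1(\mu)}\le C\theta^n\|\varphi\|_{C^2}.
\]
If $\varphi$ is only of class $C^\beta$, mollifying at scale $t\le1$ bounds the left side by $C(t^\beta+t^{-2}\theta^n)\|\varphi\|_{C^\beta}$. Take $t=\theta^{n/3}$. Assertion (4) follows, since $\pair{\mu}{\varphi\cdot(\xi\circ f^n)}=\pair{\mu}{\xi\,\Lambda^n\varphi}$.
\end{proof}

\subsection{Positivity of the exponents}
Let $\chi$ be the smallest Lyapunov exponent of $\mu$. It is finite by Theorem \ref{DS}(b). Let $\hat\mu$ be the natural extension of $\mu$ to the space of backward orbits $\hat x=(x_{-n})_{n\ge0}$ in $J$. It is mixing. The next lemma is the construction of inverse branches of \cite{BD99}. We give the proof because the sign of $\chi$ is not yet known.

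\begin{lemma}\label{pesin}
Let $\eps>0$. For $\hat\mu$-almost every $\hat x$ there is $r=r(\hat x)>0$, measurable in $\hat x$, with the following property. For all $n\ge1$, the inverse branch $g_n$ of $f^n$ sending $x_0$ to $x_{-n}$ is defined on $B\bigl(x_0,r\min\{1,e^{n(\chi-\eps)}\}\bigr)$, and on this ball
\[
\Lip g_n\le r^{-1}e^{-n(\chi-\eps)},\qquad \|D_{x_0}g_n\|\ge re^{-n(\chi+\eps)} .
\]
\end{lemma}

\begin{proof}
The last inequality follows from Oseledets' theorem. Put $\delta=\eps/3$. Choose $N$ such that the function $b(x)=\log\|(D_xf^N)^{-1}\|$, which is integrable and bounded below on $J$, satisfies $\pair{\mu}{b}<N(-\chi+\delta)$. By \eqref{IFT} there is $c>0$ such that, for $x\in J$ with $b(x)<\infty$, the branch of $f^{-N}$ sending $f^N(x)$ to $x$ is defined and $e^{b(x)+\delta}$-Lipschitz on $B(f^N(x),ce^{-2b(x)})$.

By Birkhoff's theorem, for almost every $\hat x$ there is $C=C(\hat x)\ge1$ such that, for all $j\ge0$,
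\[
\prod_{i=1}^je^{b(x_{-iN})+\delta}\le Ce^{-jN(\chi-2\delta)},\qquad ce^{-2b(x_{-(j+1)N})}\ge C^{-1}e^{-jN\delta}.
\]
So the first $l$ branches along $\hat x$ can be composed on $B(x_0,t)$ as soon as $t\le C^{-2}e^{jN(\chi-\eps)}$ for all $j<l$. This proves the lemma for $n=lN$. For other $n$, write $g_n=f^{lN-n}\circ g_{lN}$ with $0<lN-n<N$, and decrease $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} -- assertion (2)]
Fix $0<r_0<\dist(J,\partial U)$. Let $\eta$ be the convolution of $\mu$ with a smooth radial probability density supported in $\{r_0/2\le|v|\le r_0\}$. We estimate
\[
I_n=\pair{\eta-\mu}{\Lambda^n\varphi_0}
\]
from above and from below.

The measures $\eta$ and $\eta'=d^{-1}f^*\eta$ are smooth, with compact support in $U$. We have $I_n-I_{n+1}=\pair{\eta-\eta'}{\Lambda^n\varphi_0}$. If $H$ is pluriharmonic on $W_0$, the mean value property gives
\[
\pair{\eta'}{H}=\pair{\eta}{\Lambda H}=\pair{\mu}{\Lambda H}=\pair{\mu}{H}=\pair{\eta}{H}.
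\]
Since $W$ is convex, every positive closed $(1,1)$-current $T$ on $W$ has a potential on $W_0$ whose $L^1$ norm is at most $C\|T\|_W$. Hence $|I_n-I_{n+1}|\le C\|dd^c\Lambda^n\varphi_0\|_W$. Moreover $I_n\to0$ by Theorem \ref{DS}(c). By assertion (1) we may choose $\vartheta$ with $d_{k-1}/d<\vartheta<1$, and summation gives
\begin{equation}\label{upper}
I_n\le C\vartheta^n .
\end{equation}

Next, let $z\in J$ and $t\le r_0/2$, and let $\mathcal G$ be a set of inverse branches of $f^n$ on $B(z,t)$. The function $\Lambda^n\varphi_0-d^{-n}\sum_{g\in\mathcal G}|g|^2$ is psh on this ball, since it is the contribution of the remaining preimages. By orthogonality of monomials, the mean of $|g|^2$ on the sphere of center $z$ and radius $t'<t$ is at least $|g(z)|^2+t'^2\|D_zg\|^2/k$. Spherical means of psh functions increase with the radius. So the mean of $\Lambda^n\varphi_0$ on any sphere of center $z$ and radius in $[r_0/2,r_0]$ is at least
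\[
\Lambda^n\varphi_0(z)+\frac{t^2}{k\,d^n}\sum_{g\in\mathcal G}\|D_zg\|^2 .
\]

Given $\eps>0$, choose $r\le r_0/2$ and a compact set $G$ of positive $\hat\mu$-measure on which $r(\hat x)\ge r$. Put $Y_n=\{x_{-n}:\hat x\in G\}$, so that $\mu(Y_n)\ge\hat\mu(G)$. Take $t=r\min\{1,e^{n(\chi-\eps)}\}$, and let $\mathcal G$ consist of the branches sending $z$ into $Y_n$. There are $d^n\Lambda^n\mathbf 1_{Y_n}(z)$ of them. Integrating in $z$ with respect to $\mu$, we obtain
\[
I_n\ge\frac{r^4\hat\mu(G)}{k}\,\min\{1,e^{2n(\chi-\eps)}\}\,e^{-2n(\chi+\eps)} .
\]
Compare this with \eqref{upper} and let $\eps\to0$. We find $\min\{e^{-2\chi},1\}\le\vartheta<1$, so $e^{-2\chi}\le\vartheta$. It remains to let $\vartheta$ decrease to $d_{k-1}/d$.
\end{proof}

\begin{remark}\label{example}
Following an example in \cite{DS10}, consider $f(z,w)=(az,w^2)$ with $1<a\le\sqrt2$, where $V$ is the bidisc of radius $2$. Here $d=2$ and $X=\{z=0\}$, so the topological degree is not large. The mass of $(f^n)_*\omega$ is comparable to $1+2^na^{-2n}$, so $d_1=2/a^2$. The smallest exponent is $\log a=\frac12\log(d/d_1)$. Thus the bound in assertion (2) is sharp, and $d_{k-1}/d$ can be arbitrarily close to $1$.
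\end{remark}

\subsection{Distribution of repelling cycles}
Now that $\chi>0$, the closing argument of Briend and Duval \cite{BD99} applies.

\begin{proof}[Proof of Theorem \ref{main} -- assertion (3)]
The measures $\mu_n=d^{-n}\sum_{a\in R_n}\delta_a$ have mass at most $1$ by Theorem \ref{DS}(d). So it suffices to prove that every limit point $\mu'$ of $(\mu_n)$ satisfies $\mu'\ge\mu$.

Apply Lemma \ref{pesin} with $\eps=\chi/2$. Put $G_r=\{\hat x:r(\hat x)\ge r\}$, and let $\mu^r$ be the image of $\hat\mu|_{G_r}$ under $\hat x\mapsto x_0$. Then $\mu^r$ increases to $\mu$ as $r\to0$. Let $B'\Subset B$ be concentric balls of diameter less than $r$, with $\mu(B')>0$. By mixing, the sets
\[
E_n=\{\hat x\in G_r:\ x_0\in B',\ x_{-n}\in B'\}
\]
satisfy $\hat\mu(E_n)\to\mu^r(B')\mu(B')$.

For large $n$ and every $\hat x\in E_n$, the branch $g_n$ is a contraction of $\overline B$ into $B$. Its fixed point is a repelling fixed point of $f^n$. This point lies in $J$, being the limit of the orbit of $x_0\in J$ under $g_n$. Distinct branches have disjoint images, hence distinct fixed points. A given branch $g$ accounts for a subset of $E_n$ of measure at most $\mu(g(B'))=d^{-n}\mu(B')$. Therefore
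\[
\liminf_{n\to\infty}\mu_n(B)\ge\mu^r(B').
\]
It follows that $\mu'(\overline B)\ge\mu^r(B')$, and this is trivially true if $\mu(B')=0$. Letting $B'$ and $B$ decrease to a closed ball, we see that $\mu'$ gives at least as much mass as $\mu^r$ to every closed ball of diameter less than $r$. By the Vitali--Besicovitch covering theorem, $\mu'\ge\mu^r$. Letting $r\to0$ gives $\mu'\ge\mu$.
\end{proof}

\end{document}
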